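\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{alem}{Lemma}
\renewcommand{\thealem}{A.\arabic{alem}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\schr}{e^{it\Delta}}
\newcommand{\mix}[2]{L^{#1}_tL^{#2}_x}
\newcommand{\inp}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Mixed norm estimates without wave packets]
{Mixed norm estimates of Schr\"odinger waves without wave packets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B10, 42B20, 35Q41}
\keywords{mixed norm estimates, bilinear Strichartz estimates, bilinear
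restriction, almost orthogonality}

\begin{abstract}
In this paper we give a short proof of the bilinear mixed norm estimate of
Chae, Cho and Lee for Schr\"odinger waves, in all dimensions and in the full
range of exponents. It rests on H\"ormander's $L^2$ bound for nondegenerate
oscillatory integrals and on a bisection of the time axis. Wave packets,
incidence geometry and $\epsilon$-removal are not used, and Tao's bilinear
restriction theorem for the paraboloid is obtained as a special case of the
argument.
\end{abstract}

\maketitle

\section{Introduction}

A pair $(q,r)$ with $q,r\ge2$ is called \emph{admissible} if
$\frac2q=n(\frac12-\frac1r)$. For admissible pairs with $q>2$, the free
Schr\"odinger waves on $\R^n$ obey the classical Strichartz estimate
(see \cite{kt})
\begin{equation}\label{str}
\|\schr f\|_{\mix qr}\lesssim\|f\|_{L^2}.
\end{equation}
By H\"older's inequality the product of two waves then lies in
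$\mix{q/2}{r/2}$. If the two frequencies are very different, the product is
smaller than this argument suggests. Bourgain \cite{bo} proved such a gain in
$L^2_{t,x}$ when $n=2$, and Keraani and Vargas \cite{kv} obtained one in
$L^{(n+2)/n}_{t,x}$ in higher dimensions. For mixed norms the main result is
the following theorem of Chae, Cho and Lee \cite[Theorem 1.1]{ccl}.

\begin{thm}\label{main}
Let $n\ge2$ and let $(q,r)$ be admissible with $2<r\le4$ and $q>2$. If
$|s|<1-2/r$, then
\begin{equation}\label{bilinear}
\|\schr f\,\schr g\|_{\mix{q/2}{r/2}}\lesssim\|f\|_{\dot H^s}\|g\|_{\dot H^{-s}}.
\end{equation}
\end{thm}

\noindent In \cite{ccl} the theorem is stated for $r<4$. It is also shown there
that $|s|\le1-2/r$ is necessary, and \eqref{bilinear} is applied to the
smoothing property of the mass critical equation with power nonlinearity.

The difficulty lies in the case $n\ge3$. The proof in \cite{ccl} starts from
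the mixed norm version, due to Lee and Vargas \cite{lv}, of Tao's bilinear
restriction theorem \cite{t}. For $n\ge4$ it needs in addition an induction on
scales, based on Tao's relation between tubes and cubes, and a globalization
lemma. Later Candy \cite{ca} proved multiscale bilinear estimates for general
phases by means of wave tables. These also imply Theorem \ref{main}, and they
remove an $\epsilon$-loss from the frequency localized bounds of \cite{ccl}.
All the proofs known to us depend on wave packets and on the induction on
scales which goes back to Wolff \cite{w}.

\smallskip

Our purpose is to prove Theorem \ref{main} without this machinery. The
estimates themselves are not new. By duality, what has to be bounded is the
norm on $L^2(\R^n)$ of a frequency localized form of the operator
\[
T_w=\int e^{-it\Delta}\,w(t,\cdot)\,\schr\,dt .
\]
The main observation (Lemma \ref{orth}) is that if $w_1$ and $w_2$ live at
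times a distance $\sim R$ apart, then $T_{w_1}^*T_{w_2}$ and
$T_{w_1}T_{w_2}^*$ have norm
$O(R^{-\frac{n-1}2}\|w_1\|_{L^2}\|w_2\|_{L^2})$. After a linear change of
variables this is an $L^2$ bound for an oscillatory integral with an explicit
nondegenerate phase. It follows that the past and the future of any instant
contribute almost orthogonally to $T_w$. Cutting $w$ into two parts of equal
norm then finishes the proof. Besides \eqref{str}, we use two textbook facts:
H\"ormander's $L^2$ estimate and Riesz--Thorin interpolation.

Several ingredients come from elsewhere. The operator $T_w$ was used by Frank,
Lewin, Lieb and Seiringer \cite{flls} to study Strichartz estimates for
orthonormal functions. The change of variables is modeled on the treatment of
two overlapping pair interactions in three-body scattering (cf.\ Iorio and
O'Carroll \cite{io}). Controlling a sum of operators through both kinds of
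cross products is the idea of the Cotlar--Stein lemma \cite[Chapter VII]{st}.
The dyadic decomposition of the time separation is as in Keel and Tao
\cite{kt}, and the bisection according to the norm is borrowed from Christ and
Kiselev \cite{ck}.

\smallskip

The rest of the paper is arranged in this way. In Section 2 we prove a
frequency localized estimate and deduce Theorem \ref{main} from it. In the
appendix we state the two textbook facts and recall their proofs.

\smallskip

We use the following notation.

\smallskip
\noindent$\bullet$ $A\lesssim B$ stands for $A\le CB$, where $C$ may depend on
$n$, the exponents and fixed cutoff functions. The closed ball of radius $\rho$
about $\xi_0$ is $B(\xi_0,\rho)$.

\smallskip
\noindent$\bullet$ Mixed norms are taken over $\R\times\R^n$. We write
$\inp fg=\int f\overline g\,dx$, and $\|\cdot\|$ without a subscript is the
operator norm on a Hilbert space.

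\smallskip
\noindent$\bullet$ $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$, and $m(D)$
is the multiplier with symbol $m$, so that $\schr=e^{-it|D|^2}$. For $w=w(t,x)$,
$\widehat w(t,k)$ and $\widetilde w(\tau,k)$ are the spatial and the space-time
Fourier transforms.

\smallskip
\noindent$\bullet$ A \emph{step function} is a finite linear combination of
characteristic functions of bounded, axis-parallel boxes in $\R\times\R^n$.

\section{Interaction estimates for two Schr\"odinger waves}

In this section we first estimate the product of two waves with separated
frequencies, keeping track of the size of one of the Fourier supports.

\begin{prop}\label{local}
Let $n\ge2$, $2<r\le4$, $q>2$ and
$1-\frac2r\le\frac2q<(n+1)(\frac12-\frac1r)$. Fix a compact set
$K\subset\R^n\setminus\{0\}$. If $\supp\widehat f\subset B(\xi_0,\rho)$ and
$\supp\widehat f-\supp\widehat g\subset K$, then
\[
\|\schr f\,\schr g\|_{\mix{q/2}{r/2}}\lesssim\rho^{\alpha}\|f\|_{L^2}\|g\|_{L^2},
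\qquad \alpha=(n+1)\Big(1-\frac2r\Big)-\frac4q,
\]
with a constant depending only on $n,q,r$ and $K$.
\end{prop}

This is \cite[Proposition 2.1]{ccl} with $\rho^\alpha$ in place of
$\rho^{\alpha-\epsilon}$, and in this form it is contained in \cite{ca}. The
exponent $\alpha$ is optimal by an example in \cite{ccl}.

\begin{rem}
For $q=r$, Proposition \ref{local} bounds the product in $L^{r/2}_{t,x}$ for
$\frac{n+3}{n+1}<\frac r2\le2$. This is the bilinear restriction theorem for
the paraboloid \cite{t}. We do not treat $q=2$, for which see \cite{ca}, or the
line $\alpha=0$, for which see \cite{jl,y}. Neither occurs in Theorem
\ref{main}.
\end{rem}

\subsection{Proof of Proposition \ref{local}}
Put $\sigma=1-\frac2r$ and $\frac1p=1-\frac2q$. The hypotheses say that
\begin{equation}\label{exponents}
0<\sigma\le\tfrac12,\qquad p<\infty,\qquad \tfrac2q-\sigma\ge0,\qquad
\alpha=(n+1)\sigma-\tfrac4q>0,
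\end{equation}
and $\mix{q/2}{r/2}$ is the dual of $Z=\mix{p}{1/\sigma}$.

Let $u=\schr f$ and $v=\schr g$. We may replace $uv$ by $u\overline v$, whose
spatial Fourier transform is supported in $K$. By a finite partition of unity
on $K$ it suffices to estimate $\beta(D)(u\overline v)$, where
$\beta\in C_0^\infty(\R^n\setminus\{0\})$ is real and its support is so small
that
\begin{equation}\label{sector}
k\cdot k'>0\quad\text{for all }k,k'\in\supp\beta .
\end{equation}
Fix a real $\chi\in C_0^\infty$, supported in $B(0,2)$ and equal to $1$ on
$B(0,1)$, and let $\chi_\rho(\xi)=\chi((\xi-\xi_0)/\rho)$. For
$a\in\mix1\infty$ and for a step function $w$ we define operators on
$L^2(\R^n)$ by
\[
T_a=\int e^{-it\Delta}a(t,\cdot)\schr\,dt,\qquad
S_w=\chi_\rho(D)\,T_{\beta(D)w}.
\]
Here $a(t,\cdot)$ acts by multiplication and the integral is understood weakly.
Clearly $T_a^*=T_{\overline a}$ and $\|T_a\|\le\|a\|_{\mix1\infty}$. Since
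$\chi_\rho(D)f=f$, we have
\[
\inp{S_wg}{f}=\iint w\;\overline{\beta(D)(u\overline v)}\,dx\,dt .
\]
Step functions are dense in $Z$, so it is enough to prove that
\begin{equation}\label{goal}
\|S_w\|\lesssim\rho^\alpha\|w\|_Z .
\end{equation}
From now on $g$ and $h$ are arbitrary functions in $L^2(\R^n)$, and all
implicit constants are independent of $\rho$ and $\xi_0$.

\smallskip

We begin with two simple bounds:
\begin{align}
\|S_w\|&\lesssim\|w\|_{\mix1b}\qquad(1\le b\le\infty),\label{energy}\\
\|S_w\|&\lesssim\rho^{\frac{n-1}2}\|w\|_{L^2_{t,x}}.\label{l2}
\end{align}
The first holds because $\beta(D)$ maps $L^b$ to $L^\infty$. The second is the
dual form of the usual bilinear $L^2$ estimate \cite{bo}. To prove it, note
that if $\widehat a(t,k)$ is bounded and compactly supported, then
\begin{equation}\label{fourier}
\widehat{T_ag}(\xi)=(2\pi)^{-n}\iint e^{it(2\xi\cdot k-|k|^2)}\,
\widehat a(t,k)\,\widehat g(\xi-k)\,dt\,dk .
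\end{equation}
Take $a=\beta(D)w$, integrate in $t$, and use the Cauchy--Schwarz inequality in
$k$. This gives
\[
\|S_w\|^2\lesssim\int_{\supp\beta}\int_{B(\xi_0,2\rho)}
|\widetilde w(|k|^2-2\xi\cdot k,k)|^2\,d\xi\,dk .
\]
The integrand depends on $\xi$ only through its component along $k$, and
$|k|\gtrsim1$. Hence the inner integral is
$\lesssim\rho^{n-1}\int|\widetilde w(\tau,k)|^2d\tau$, and \eqref{l2} follows.

For two step functions we now set
\[
[w_1,w_2]=\|S_{w_1}^*S_{w_2}\|+\|S_{w_1}S_{w_2}^*\| .
\]
This is subadditive in each argument. The next lemma is the heart of the proof.

\begin{lem}\label{orth}
Let $R>0$, $t_0\in\R$, and let $I_1,I_2\subset[t_0-2R,t_0+2R]$ be intervals with
$\dist(I_1,I_2)\ge R$. If $w_j$ is a step function vanishing for $t\notin I_j$,
$j=1,2$, then uniformly in $R$ and $t_0$
\begin{equation}\label{cross}
[w_1,w_2]\lesssim R^{-\frac{n-1}2}\|w_1\|_{L^2_{t,x}}\|w_2\|_{L^2_{t,x}} .
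\end{equation}
\end{lem}

\begin{proof}
Let $a_j=\beta(D)w_j$. We show that, uniformly in $y\in\R^n$,
\begin{equation}\label{TT}
\|T_{a_1}^*e^{iy\cdot D}T_{a_2}\|\lesssim
R^{-\frac{n-1}2}\|a_1\|_{L^2_{t,x}}\|a_2\|_{L^2_{t,x}} .
\end{equation}
This bounds $S_{w_1}^*S_{w_2}=T_{a_1}^*\chi_\rho^2(D)T_{a_2}$, because
$\chi_\rho^2(D)=\int\kappa(y)e^{iy\cdot D}dy$ with $\|\kappa\|_{L^1}$ independent
of $\rho$ and $\xi_0$. Since $\overline{a_j}=\beta(-D)\overline{w_j}$ and
$\beta(-\,\cdot)$ also satisfies \eqref{sector}, the case $y=0$ bounds
$S_{w_1}S_{w_2}^*=\chi_\rho(D)T_{\overline{a_1}}^*T_{\overline{a_2}}\chi_\rho(D)$
as well.

By \eqref{fourier} and Plancherel's theorem,
$(2\pi)^{3n}\inp{e^{iy\cdot D}T_{a_2}h}{T_{a_1}g}$ is the absolutely convergent
integral, over all $\xi,t,k,t',k'$, of
\[
e^{iy\cdot\xi+it'(2\xi\cdot k'-|k'|^2)-it(2\xi\cdot k-|k|^2)}\;
\widehat{a_2}(t',k')\,\widehat h(\xi-k')\;
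\overline{\widehat{a_1}(t,k)\,\widehat g(\xi-k)} .
\]
We substitute $\xi=\zeta+k+k'$. The factor $\widehat h$ then depends on $k$
rather than $k'$, and $\widehat g$ on $k'$ rather than $k$. So the integral
equals $\int\mathcal B(F_\zeta,G_\zeta)\,d\zeta$, where
\begin{align*}
\mathcal B(F,G)&=\int e^{2i(t'-t)k\cdot k'}F(t,k)\,G(t',k')\,dt\,dk\,dt'dk',\\
F_\zeta(t,k)&=e^{iy\cdot k-it(2\zeta\cdot k+|k|^2)}\;
\overline{\widehat{a_1}(t,k)}\;\widehat h(\zeta+k),\\
G_\zeta(t',k')&=e^{iy\cdot(\zeta+k')+it'(2\zeta\cdot k'+|k'|^2)}\;
\widehat{a_2}(t',k')\;\overline{\widehat g(\zeta+k')} .
\end{align*}
We claim that if $F$ and $G$ vanish outside $I_1\times\supp\beta$ and
$I_2\times\supp\beta$, respectively, then
\begin{equation}\label{B}
|\mathcal B(F,G)|\lesssim R^{-\frac{n-1}2}\|F\|_{L^2}\|G\|_{L^2}.
\end{equation}
This implies \eqref{TT} by the Cauchy--Schwarz inequality in $\zeta$, since
\[
\int\|F_\zeta\|_{L^2}^2\,d\zeta=\|\widehat{a_1}\|_{L^2}^2\|\widehat h\|_{L^2}^2,
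\qquad
\int\|G_\zeta\|_{L^2}^2\,d\zeta=\|\widehat{a_2}\|_{L^2}^2\|\widehat g\|_{L^2}^2 .
\]

To prove \eqref{B}, write $t=t_0+R\tau$ and $t'=t_0+R\tau'$. The phase becomes
$2R\phi$ with $\phi=(\tau'-\tau)\,k\cdot k'$, and
\[
\det\frac{\partial^2\phi}{\partial(\tau,k)\,\partial(\tau',k')}
=\det\begin{pmatrix}0&-k^{\mathsf T}\\ k'&(\tau'-\tau)\,\mathrm{Id}_n\end{pmatrix}
=(\tau'-\tau)^{n-1}\,k\cdot k' .
\]
The integrand vanishes outside the fixed compact set
\[
\{|\tau|,|\tau'|\le2,\quad|\tau'-\tau|\ge1,\quad k,k'\in\supp\beta\},
\]
on which the determinant is nonzero by \eqref{sector}. We may therefore insert a
fixed smooth cutoff which equals $1$ on this set and is supported where the
determinant is nonzero. H\"ormander's estimate (Lemma \ref{hormander}) in
dimension $n+1$ gives the factor $R^{-\frac{n+1}2}$. The Jacobian of the
substitution is $R^2$, and each of the two $L^2$ norms is multiplied by
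$R^{-\frac12}$. The product of these factors is $R^{-\frac{n-1}2}$, which proves
\eqref{B}.
\end{proof}

\begin{rem}
Freezing $t,t'$ and using Plancherel's theorem in $k$ would give only
$R^{-\frac{n-2}2}$ in \eqref{B}. The additional $R^{-\frac12}$ comes from the
oscillation in time, through the condition $k\cdot k'\ne0$. Compare the
separation conditions of Lee \cite{l} and Vargas \cite{v} for the hyperbolic
paraboloid.
\end{rem}

Next we pass to the norm of $Z$ and remove the gap between the time supports.

\begin{lem}\label{pastfuture}
Let $t_0\in\R$, and let $w_-$ and $w_+$ be step functions vanishing for $t>t_0$
and for $t<t_0$, respectively. Then, uniformly in $t_0$,
\[
[w_-,w_+]\lesssim\rho^{2\alpha}\|w_-\|_Z\|w_+\|_Z .
\]
\end{lem}

\begin{proof}
To simplify notation let $t_0=0$. Put $R_0=\rho^{-2}$. Up to a null set, the
quadrant $(-\infty,0)\times(0,\infty)$ is the disjoint union of the square
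$(-R_0,0)\times(0,R_0)$, to which we assign the size $R=R_0$, and the rectangles
\[
(-2R,-R)\times(0,2R),\qquad(-R,0)\times(R,2R)
\]
of sizes $R=2^jR_0$, $j\ge0$. Let $I_1\times I_2$ be one of these pieces, of size
$R$, and let $w_1,w_2$ be any step functions vanishing for $t\notin I_1$ and
$t\notin I_2$, respectively. Then \eqref{cross} holds, by \eqref{l2} for the
square and by Lemma \ref{orth} for the other pieces. From \eqref{energy} we also
have
\[
[w_1,w_2]\lesssim\|w_1\|_{\mix1\infty}\|w_2\|_{\mix1\infty}.
\]
We interpolate these two bounds by applying Lemma \ref{interpolation} to the
bilinear forms $\inp{S_{\overline{w_1}}^*S_{w_2}h}{g}$ and
$\inp{S_{w_1}S_{\overline{w_2}}^*h}{g}$ in $(w_1,w_2)$. Using then H\"older's
inequality in time and \eqref{exponents}, we get
\begin{align*}
[w_1,w_2]&\lesssim R^{-(n-1)\sigma}
\|w_1\|_{\mix{1/(1-\sigma)}{1/\sigma}}\|w_2\|_{\mix{1/(1-\sigma)}{1/\sigma}}\\
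&\lesssim R^{-(n-1)\sigma+2(\frac2q-\sigma)}\|w_1\|_Z\|w_2\|_Z
=R^{-\alpha}\|w_1\|_Z\|w_2\|_Z .
\end{align*}
Now take $w_1=\mathbf 1_{I_1}(t)w_-$ and $w_2=\mathbf 1_{I_2}(t)w_+$, and sum over
the pieces, of which only finitely many contribute. The lemma follows because
$\alpha>0$, so that $\sum_{j\ge0}(2^jR_0)^{-\alpha}\lesssim\rho^{2\alpha}$.
\end{proof}

To finish the proof we use the fact that any two bounded operators $X,Y$ on
$L^2$ satisfy
\begin{equation}\label{two}
\|X+Y\|^2\le\max(\|X\|,\|Y\|)^2+2\|X^*Y\|+\|XY^*\| .
\end{equation}
Indeed, expanding $(X+Y)^*(X+Y)$ gives
$\|X+Y\|^2\le\|X^*X+Y^*Y\|+2\|X^*Y\|$. If $V:L^2\to L^2\oplus L^2$ is defined by
$Vh=(Xh,Yh)$, then
\[
\|X^*X+Y^*Y\|=\|V^*V\|=\|VV^*\|
=\left\|\begin{pmatrix}XX^*&XY^*\\ YX^*&YY^*\end{pmatrix}\right\| .
\]
The diagonal part of this matrix has norm $\max(\|X\|,\|Y\|)^2$ and the
off-diagonal part has norm $\|XY^*\|$. This proves \eqref{two}.

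Fix $L>0$, and let $M$ be the least constant such that $\|S_w\|\le M\|w\|_Z$ for
all step functions $w$ vanishing for $|t|>L$. It is finite by \eqref{energy}
with $b=1/\sigma$ and H\"older's inequality in time. Take such a $w$ with
$\|w\|_Z=1$. By continuity there is a $t_0$ for which
$w_-=\mathbf 1_{\{t\le t_0\}}w$ and $w_+=\mathbf 1_{\{t>t_0\}}w$ both have norm
$2^{-1/p}$ in $Z$. Apply \eqref{two} to $X=S_{w_-}$ and $Y=S_{w_+}$. By Lemma
\ref{pastfuture},
\[
\|S_w\|^2\le2^{-2/p}M^2+C\rho^{2\alpha},
\]
with $C$ independent of $L$. Taking the supremum over $w$ we find
$(1-2^{-2/p})M^2\le C\rho^{2\alpha}$. Since $p<\infty$, it follows that
$M\lesssim\rho^\alpha$ uniformly in $L$. This is \eqref{goal}, and Proposition
\ref{local} is proved. \qed

\subsection{Proof of Theorem \ref{main}: Summation over frequencies}
What remains is the standard dyadic summation, as in \cite{ccl}. For
$N\in2^{\mathbb Z}$ define $f_N$ by
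$\widehat{f_N}=\mathbf 1_{\{N/2<|\xi|\le N\}}\widehat f$. We keep the notation
$\sigma=1-2/r$.

\begin{cor}\label{dyadic}
Let $n,q,r$ be as in Theorem \ref{main}. Then for $N_1,N_2\in2^{\mathbb Z}$
\[
\|\schr f_{N_1}\schr g_{N_2}\|_{\mix{q/2}{r/2}}\lesssim
\min\Big(\frac{N_1}{N_2},\frac{N_2}{N_1}\Big)^{\sigma}
\|f_{N_1}\|_{L^2}\|g_{N_2}\|_{L^2}.
\]
\end{cor}

\begin{proof}
Since $(q,r)$ is admissible, the estimate is invariant under parabolic scaling.
By this and symmetry we may assume $N_1\le N_2=1$. If $N_1\ge\frac12$, we use
H\"older's inequality and \eqref{str}. If $N_1\le\frac14$, we use Proposition
\ref{local} with $\xi_0=0$, $\rho=N_1$ and $K=\{\frac14\le|k|\le\frac54\}$. It
applies because $\frac2q=\frac n2\sigma$ lies in $[\sigma,\frac{n+1}2\sigma)$,
and it gives the exponent $\alpha=(n+1)\sigma-n\sigma=\sigma$.
\end{proof}

By density it suffices to prove \eqref{bilinear} when only finitely many of the
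$f_N$ and $g_N$ are nonzero. As $q/2,r/2\ge1$, the triangle inequality and
Corollary \ref{dyadic} bound its left hand side by a constant times
\[
\sum_{j,l\in\mathbb Z}2^{-(\sigma-|s|)|j-l|}\,
\big(2^{js}\|f_{2^j}\|_{L^2}\big)\big(2^{-ls}\|g_{2^l}\|_{L^2}\big).
\]
For each fixed value of $j-l$ we apply the Cauchy--Schwarz inequality. The
remaining geometric series converges because $|s|<\sigma$, and we obtain the
bound $C\|f\|_{\dot H^s}\|g\|_{\dot H^{-s}}$. Theorem \ref{main} is proved. \qed

\section*{Appendix}

\subsection*{Oscillatory integrals}
The following estimate is due to H\"ormander \cite{h}; see also
\cite[Chapter IX, \S1.1]{st}.

\begin{alem}\label{hormander}
Let $\phi\in C^\infty(\R^d\times\R^d)$ be real, let
$\psi\in C_0^\infty(\R^d\times\R^d)$, and suppose that
$\det\partial_z\partial_{z'}\phi\ne0$ on $\supp\psi$. Then for all $\lambda>0$
\[
\Big|\iint e^{i\lambda\phi(z,z')}\psi(z,z')F(z)G(z')\,dz\,dz'\Big|
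\le C_{\phi,\psi}\,\lambda^{-d/2}\|F\|_{L^2}\|G\|_{L^2}.
\]
\end{alem}

\begin{proof}
Let $\Phi=\phi(z,z')-\phi(z,z'')$. By a partition of unity we may assume that
$\supp\psi$ is so small that $|\nabla_z\Phi|\gtrsim|z'-z''|$ whenever $(z,z')$
and $(z,z'')$ belong to it. Every $z$-derivative of $\Phi$ is $O(|z'-z''|)$
there. Let $U$ be the operator with kernel $e^{i\lambda\phi}\psi$. Integration
by parts in $z$ shows that the kernel of $U^*U$ is
$O((1+\lambda|z'-z''|)^{-d-1})$. Schur's test gives
$\|U^*U\|\lesssim\lambda^{-d}$.
\end{proof}

\subsection*{Interpolation}
We used the following case of the Riesz--Thorin theorem for mixed norms
(cf.\ \cite{bp}).

\begin{alem}\label{interpolation}
Let $I_1,I_2$ be intervals, and let $\Lambda(w_1,w_2)$ be a bilinear form on
step functions $w_j$ vanishing for $t\notin I_j$. Suppose that $|\Lambda(w_1,w_2)|$
is bounded both by $M_0\prod_j\|w_j\|_{\mix1\infty}$ and by
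$M_1\prod_j\|w_j\|_{L^2_{t,x}}$. Then for $0<\sigma\le\frac12$
\[
|\Lambda(w_1,w_2)|\le M_0^{1-2\sigma}M_1^{2\sigma}
\prod_{j=1}^2\|w_j\|_{\mix{1/(1-\sigma)}{1/\sigma}} .
\]
\end{alem}

\begin{proof}
Normalize the two norms on the right to be $1$, and let
$m_j(t)=\|w_j(t,\cdot)\|_{L^{1/\sigma}}$. For $z\in\mathbb C$ define the step
function
\[
w_{j,z}=m_j^{\frac{1-z/2}{1-\sigma}}
\Big(\frac{|w_j|}{m_j}\Big)^{\frac z{2\sigma}}\frac{w_j}{|w_j|}
\]
where $w_j\ne0$, and $w_{j,z}=0$ elsewhere. It has norm $1$ in $\mix1\infty$ if
$\operatorname{Re}z=0$, it has norm $1$ in $L^2_{t,x}$ if $\operatorname{Re}z=1$,
and it equals $w_j$ if $z=2\sigma$. The function $\Lambda(w_{1,z},w_{2,z})$ is
entire and bounded on $0\le\operatorname{Re}z\le1$, so the three lines theorem
gives the result.
\end{proof}

\end{document}
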